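\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,theorem}

\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\E{{\sf E}}
\def\T{^{\sf T}}
\def\SSS{{\cal S}}
\def\VV{{\cal V}}
\def\XX{{\cal X}}
\def\tr{\mathop{\rm tr}}
\def\poly{{\rm poly}}
\def\EVAL{{\rm EVAL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\theorembodyfont{\rmfamily}
\newtheorem{example}[theorem]{Example}
\newenvironment{proof}{\noindent{\bf Proof. }}{\hfill$\square$\medskip}

\begin{document}

\title{Gaussian graphons and the complexity of\\ reflection positive graph parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the homomorphism density $t(.,W)$ of a graphon $W$ is
\#P-hard to evaluate unless every component of $W$ is Gaussian. No
smoothness, algebraicity or computability of $W$ is assumed. The same
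condition determines whether the Weisfeiler--Leman dimension of
$t(.,W)$ is finite: it is at most $2$ in the Gaussian case and infinite
otherwise. This extends the hardness theorems of Dyer--Greenhill and
Bulatov--Grohe from finite target graphs to all normalized,
multiplicative, reflection positive parameters of simple graphs. In
physical terms, among bounded nonnegative pair interactions only free
fields escape \#P-hardness.
\end{abstract}

\section{Introduction}

If $H$ is a finite weighted graph, then the homomorphism number
$\hom(G,H)$ is the partition function of a spin system on $G$ whose
states are the nodes of $H$. Freedman, Lov\'asz and Schrijver \cite{FLS}
characterized these graph parameters by reflection positivity and
exponentially bounded connection rank. They also observed that without
the rank condition, the states may form a continuum. Such parameters
have the form
\begin{equation}\label{DENS}
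t(G,W)=\int_{\Omega^{V(G)}}\prod_{vw\in E(G)}W(x_v,x_w)\prod_{v\in V(G)}d\mu(x_v),
\end{equation}
where $(\Omega,\mu)$ is a probability space. A symmetric measurable
function $W:\Omega^2\to[0,1]$ is called a {\it graphon}. Lov\'asz and
Szegedy \cite{LS} proved that a parameter of simple graphs equals
$t(.,W)$ for a graphon $W$ if and only if it is multiplicative, has
value $1$ on a single node, and is reflection positive (parallel edges
being merged after gluing). These parameters include the partition
functions of the XY, Heisenberg, $\varphi^4$ and hard sphere models.

Which of them can be computed efficiently? For finite $H$ this is well
understood. Dyer and Greenhill \cite{DG} settled the unweighted case.
Bulatov and Grohe \cite{BG} proved that for nonnegative weights the
problem is \#P-hard unless the weight matrix splits into blocks of rank
one. Real and complex weights were classified in \cite{GGJT} and
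\cite{CCL}. The proofs interpolate over the finitely many entries and
eigenvalues of a matrix, and do not apply to infinite state spaces.

In fact, the answer changes there. Two kinds of graphons are easy:

\smallskip

(a) If $W(x,y)=u(x)u(y)$, then the integral (\ref{DENS}) is a product
over the nodes of $G$. This is the tractable case of Bulatov and Grohe.

\smallskip

(b) If $\mu$ is the standard normal distribution on $\R$ and
$W(x,y)=e^{-(x-y)^2}$, then $t(G,W)=\det(I+2L_G)^{-1/2}$, where $L_G$ is
the Laplacian of $G$. This is the {\it free field}. Here $W$ is positive
and has infinite rank.

\smallskip

Our main result says that every graphon is hard unless its components
are {\it Gaussian}, a common generalization of (a) and (b).

The proof studies the logarithm of the kernel of a long path. Its
expansion has coefficients of finite rank. If the functions occurring in
them are normally distributed, then we identify the eigenfunctions of
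$W$ as Hermite polynomials. Otherwise some cumulant of order at least
$3$ is nonzero, and we use it to count the solutions of a Boolean
formula. Replacing edges by bundles of paths is a classical device
\cite{JVW,DG}. To isolate the cumulant we use Curticapean's idea
\cite{Cur} of filtering a linear combination of homomorphism numbers
with the graphs of Cai, F\"urer and Immerman \cite{CFI}.

\section{Evaluation, Gaussian graphons and Weisfeiler--Leman dimension}

\subsection{Two measures of complexity}

Unless stated otherwise, graphs are finite and simple, and identities
between functions hold almost everywhere. We write $\poly(n)$ for a
quantity bounded by a polynomial in $n$, which may depend on $W$.

For a fixed graphon $W$, the problem $\EVAL(W)$ is the following: given
a graph $G$ and an integer $p$ in unary, find a rational number within
$2^{-p}$ of $t(G,W)$. We call it {\it \#P-hard} if there is a
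deterministic polynomial time machine that solves \#SAT with any oracle
giving correct answers to $\EVAL(W)$.

The second measure needs no complexity assumption. The {\it
Weisfeiler--Leman dimension}, or {\it WL-dimension}, of a graph
parameter is the least $k$ such that the parameter agrees on any two
graphs not distinguished by the $k$-dimensional Weisfeiler--Leman
algorithm. It is infinite if there is no such $k$.

We use two standard facts. First, the color that the $2$-dimensional
algorithm gives to a node $v$ determines the number of nodes of each
color at each distance from $v$. It also determines the numbers of walks
and of closed walks from $v$ with any prescribed sequence of degrees.
Second, two graphs are not distinguished in dimension $k$ if and only if
Duplicator wins the {\it bijective game} with $k+1$ pairs of pebbles
\cite{CFI,Hel}. In each round of this game, Spoiler lifts a pair of
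pebbles, Duplicator names a bijection between the node sets, and Spoiler
puts the pair on a node and its image. Duplicator wins if the pebbles
always define a partial isomorphism.

\subsection{Gaussian components}

Every graphon splits into countably many connected {\it components} of
positive measure, together with a set on which its rows vanish
\cite{Jan}. A component is {\it bipartite} if it is the union of two
classes $X,X'$ such that $W=0$ on $X\times X$ and on $X'\times X'$. By a
{\it side} we mean a class of a bipartite component, or a whole
nonbipartite component. The side opposite to $X$ is denoted by $X'$, so
$X'=X$ in the nonbipartite case.

Let $h_0,h_1,\dots$ be the Hermite polynomials, orthonormal for the
standard normal distribution. For $|\sigma|<1$, Mehler's formula states
that
\begin{equation}\label{MEHLER}
M_\sigma(a,b):=\sum_{j\ge0}\sigma^jh_j(a)h_j(b)
=\frac1{\sqrt{1-\sigma^2}}
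\exp\Bigl(\frac{2\sigma ab-\sigma^2(a^2+b^2)}{2(1-\sigma^2)}\Bigr).
\end{equation}

Given a bounded positive function $u$ on a side $X$ and a number $s>0$,
let $\nu_s$ be the probability measure on $X$ proportional to $u^s\mu$.
We call a component {\it Gaussian of dimension} $r$, where
$0\le r\le\infty$, if it carries a bounded positive function $u$ and $r$
real functions $g_1,g_2,\dots$, all measurable, such that the following
hold for each of its sides $X$.

\smallskip

(G1) On $X\times X'$ we have
\[
W(x,y)=u(x)u(y)\prod_iM_{\sigma_i}(g_i(x),g_i(y)),
\]
where $0<|\sigma_i|<1$ and $\sum_i\sigma_i^2<\infty$.

\smallskip

(G2) For every integer $s\ge1$, the $g_i$ are jointly normal under
$\nu_s$. Under $\nu_2$ they are independent and standard.

\smallskip

The measure $\nu_s$ is the one that a node of degree $s$ sees. Dimension
$0$ is case (a) of the introduction. Case (b) has dimension $1$, with
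$u(x)=(3/4)^{1/4}e^{-x^2/2}$, $g_1(x)=\sqrt3\,x$ and $\sigma_1=1/2$.

If $x$ and $y$ are drawn independently from the measures $\nu_2$ of
their sides, then the partial products in (G1) form an $L^2$-bounded
martingale, and the series of logarithms converges almost surely. So the
product converges in $L^2$ and almost everywhere, and it is positive.

\subsection{Simple properties of Gaussian components}

\begin{prop}\label{DIM}
Let $W$ have a Gaussian component of dimension $r$.

{\rm(a)} If $W$ has finite rank, or if $\int W(x,y)\,d\mu(y)\ge c>0$ for
almost all $x$, then $r=0$.

{\rm(b)} If $\Omega\subseteq\R^N$ and $W$ is Lipschitz, then $r\le N$.
\end{prop}

\begin{proof}
Let $T$ be the integral operator of $W$. By (\ref{MEHLER}), on a side
$X$ we have
\[
Tu=c_0u,\qquad T\bigl(uh_j(g_i)\bigr)=c_0\sigma_i^j\,uh_j(g_i),
\qquad\text{where } c_0=\int_{X'}u^2\,d\mu .
\]
So $r\ge1$ implies infinite rank. If the degrees are at least $c$,
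choose $\delta>0$ with $\mu\{y\in X':u(y)<\delta\}\le c/2$. Then
$c_0u\ge\delta c/2$. Since $ug_i$ is bounded, each $g_i$ would be
bounded, and so $r=0$. In case (b), each $g_i$ is a quotient of two
Lipschitz functions. Hence $N+1$ of them would map almost all of $X$
into a Lebesgue null set of $\R^{N+1}$, contrary to (G2).
\end{proof}

\subsection{Homomorphism densities of Gaussian graphons}

\begin{theorem}\label{EASY}
If every component of $W$ is Gaussian, then $t(.,W)$ has WL-dimension at
most $2$. If, in addition, there are finitely many components and each
has finite dimension, then $\EVAL(W)$ has polynomial size circuits.
\end{theorem}

Circuits are needed only to store the digits of the real constants that
describe $W$.

\medskip

\begin{proof}
Let $G$ be connected with $n\ge2$ nodes and degrees $d_w$, and fix a
node $v$. For a side $X$, let $t_X(G,v)$ be the part of the integral
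(\ref{DENS}) in which $x_v\in X$. Then
\begin{equation}\label{SIDES}
t(G,W)=\sum_Xt_X(G,v).
\end{equation}
A term is $0$ if $X\ne X'$ and $G$ is not bipartite. Otherwise each
$x_w$ lies in a side $X_w\in\{X,X'\}$, determined by the parity of the
distance from $v$ to $w$. Choose the $x_w$ independently, with
distribution $\nu_{d_w}$ on $X_w$, and put
\[
\Theta_r=\sum_{i\le r}\ \sum_{ww'\in E(G)}\log M_{\sigma_i}(g_i(x_w),g_i(x_{w'})).
\]
If $r$ is the dimension of the component, then
\begin{equation}\label{FACTOR}
t_X(G,v)=\E e^{\Theta_r}\cdot\prod_w\int_{X_w}u^{d_w}\,d\mu .
\end{equation}

For finite $r$, the vector $(g_i(x_w))\in\R^{nr}$ is normal, with mean
$\eta$ and block diagonal covariance matrix $C$. The blocks of $\eta$
and $C$ at $w$ depend only on $d_w$ and $X_w$. Let $A_G$ be the
adjacency matrix of $G$, and let
\[
Q=A_G\otimes{\rm diag}\Bigl(\frac{\sigma_i}{1-\sigma_i^2}\Bigr)
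-{\rm diag}(d_w)\otimes{\rm diag}\Bigl(\frac{\sigma_i^2}{1-\sigma_i^2}\Bigr).
\]
For every real $z$ for which the expectation is finite,
\begin{equation}\label{DET}
\E e^{z\Theta_r}=\prod_{i\le r}(1-\sigma_i^2)^{-z|E(G)|/2}\cdot
\frac{\exp\bigl(\frac z2\,\eta\T Q(I-zCQ)^{-1}\eta\bigr)}{\sqrt{\det(I-zCQ)}} .
\end{equation}
So the distribution of $\Theta_r$ is determined by $|E(G)|$ and the
numbers $\tr(CQ)^j$ and $\eta\T Q(CQ)^j\eta$. These are sums over walks,
with weights depending on the degrees and sides visited. They are
therefore determined by the $2$-dimensional color of $v$. The same holds
for the distribution of $\Theta_\infty=\lim\Theta_r$. Thus the color of
$v$ determines $t(G,W)$, as well as $n$. For an arbitrary graph $G$, let
$G_v$ be the component containing $v$. The formula
$t(G,W)=\prod_vt(G_v,W)^{1/|V(G_v)|}$ now gives the first assertion.

For the second, we check that (\ref{DET}) with $z=1$ is well
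conditioned. Since $\nu_s\le e^{O(s)}\nu_2$ for $s\ge2$, Jensen's
inequality applied to $e^{g_i^2/4}$ gives $\int g_i^2\,d\nu_s=O(s)$. So
the entries of $\eta$, $C$ and $Q$ are $O(n)$. By (\ref{FACTOR}) we have
$\E e^{\Theta_r}\le2^{\poly(n)}$, and in particular $I-C^{1/2}QC^{1/2}$
is positive definite. Hence the argument of $\exp$ in (\ref{DET}) is at
least $\frac12\eta\T Q\eta\ge-\poly(n)$. The determinant is at most
$2^{\poly(n)}$. It follows that the determinant is at least
$2^{-\poly(n)}$ and the argument is at most $\poly(n)$. So we can
evaluate (\ref{FACTOR}) to $p$ digits in polynomial time, given
$\poly(n+p)$ digits of the $\sigma_i$ and of the masses, means and
covariances belonging to the degrees $s\le n$.
\end{proof}

Our main theorem shows that all other graphons behave in the opposite
way.

\begin{theorem}\label{MAIN}
Let $W$ be a graphon with a component that is not Gaussian. Then
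$\EVAL(W)$ is \#P-hard, even on connected simple bipartite graphs, and
$t(.,W)$ has infinite WL-dimension.
\end{theorem}

\begin{corollary}\label{DICH}
{\rm(a)} A normalized, multiplicative, reflection positive parameter of
simple graphs either has WL-dimension at most $2$, or has infinite
WL-dimension and is \#P-hard.

{\rm(b)} Let $W$ be a Lipschitz graphon on a subset of $\R^N$, with
finitely many components. Then $\EVAL(W)$ has polynomial size circuits
if all components are Gaussian, and is \#P-hard otherwise.

{\rm(c)} Let $W$ have finite rank, or degrees bounded away from $0$.
Then $\EVAL(W)$ has polynomial size circuits if $W$ has rank one on
$X\times X'$ for every side $X$, and is \#P-hard otherwise.
\end{corollary}

This follows from the two theorems, the characterization in \cite{LS},
and Proposition \ref{DIM}. In (c), either hypothesis implies that there
are only finitely many components.

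\section{Examples}

\begin{example}[Finite targets]
After scaling, a finite graph with nonnegative weights is a graphon of
finite rank. So Corollary \ref{DICH}(c) contains the hardness part of
the Bulatov--Grohe theorem, for arbitrary real weights. That theorem is
not used in our proof.
\end{example}

\begin{example}[Compact spins]
Let $\Omega$ be the unit sphere in $\R^N$ with the uniform measure, and
let $W(x,y)$ be proportional to $e^{\beta\langle x,y\rangle}$. For
$N=1,2,3$ we get the Ising, XY and Heisenberg models. By Corollary
\ref{DICH}(c), the problem is \#P-hard for every $N$ and every real
$\beta\ne0$. The same holds for hard spheres, where $\Omega$ is a torus
and $W$ indicates that the distance exceeds a small constant.
\end{example}

\begin{example}[Scalar fields]
Let $W(x,y)=e^{-\beta(x-y)^2}$ with $\beta>0$, and let $\mu$ be any
probability measure on $\R$ other than a point mass. We claim that
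$\EVAL(W)$ is \#P-hard unless $\mu$ is normal. This covers the
$\varphi^4$ model at every positive coupling.

Suppose that $W$ is Gaussian. For typical $y\ne y'$, the function
$\log W(x,y)-\log W(x,y')$ is a nonconstant affine function of $x$. By
(G1) it is also a limit of affine combinations of the $g_i(x)$. So
$\nu_1$ and $\nu_2$ are normal distributions. If $p_1$ and $p_2$ are
their densities, then $\mu$ has density proportional to $p_1^2/p_2$, and
so it is normal.
\end{example}

\begin{example}[Linear extensions]
Let $\Omega=[0,1]$ and let $W$ be the indicator function of $x+y\le1$.
This graphon is connected and nonbipartite, and it vanishes on a set of
positive measure, so it is not Gaussian. A bipartite graph $G$ on $n$
nodes defines a poset of height two. Substituting $1-y$ for $y$ on one
color class shows that $n!\,t(G,W)$ is the number of its linear
extensions. We recover the theorem of Dittmer and Pak \cite{DP} that
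counting linear extensions is \#P-hard for posets of height two.
\end{example}

\section{Proof of Theorem \ref{MAIN}}

\subsection{The logarithm of a long path}

Fix a side $X$ and put $Y=X'$. Consider the singular value decomposition
\[
W(x,y)=\sum_{i\ge0}\lambda_i\phi_i(x)\phi'_i(y)\qquad(x\in X,\ y\in Y),
\]
with the $\lambda_i$ positive and nonincreasing. By the Perron--Frobenius
theorem for integral operators, $\lambda:=\lambda_0$ is simple and we can
take $\phi_0,\phi_0'>0$. Bessel's inequality gives
$\sum_i\lambda_i^2\phi_i(x)^2\le1$, and the same holds for the $\phi_i'$.

Define $u=\sqrt\lambda\,\phi_0$ on $X$ and $u=\sqrt\lambda\,\phi'_0$ on
$Y$, so that $0<u\le\lambda^{-1/2}$. Let $\nu_s$ and $\nu'_s$ be the
corresponding measures on $X$ and $Y$. The functions
$\psi_i=\phi_i/\phi_0$ $(i\ge1)$ are orthonormal and have mean $0$ under
$\nu_2$. The same holds for $\psi'_i=\phi'_i/\phi'_0$ under $\nu'_2$.
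Call a function $a$ {\it tame} if $|a|\le Cu^{-e}$ for some $C$ and some
positive integer $e$. The tame functions on $X$ form an algebra
containing the $\psi_i$, and similarly on $Y$.

We work with formal series $Z=\sum_{0<\rho\le1}Z_\rho[\rho]$ that have
only finitely many nonzero terms above any positive threshold. They are
multiplied by the rule $[\rho][\rho']=[\rho\rho']$. The norm
$\|Z\|=\sum\rho^2|Z_\rho|$ is submultiplicative. For $k\ge2$, the
evaluation $Z(k)=\sum Z_\rho\rho^k$ is a ring homomorphism on the series
of finite norm. Put
\[
P=1+\sum_{\rho<1}P_\rho[\rho],\qquad
P_\rho(x,y)=\sum_{i:\ \lambda_i=\rho\lambda}\psi_i(x)\psi'_i(y).
\]
Let $W_k$ be the kernel of the $k$-th power of the operator of $W$,
which is the contribution of a path of length $k$. On $X\times Y$ we
have, for odd $k\ge3$,
\begin{equation}\label{PATH}
W_k(x,y)=\lambda^{k-1}u(x)u(y)P(k),\qquad
\|P\|\le\frac1{\lambda u(x)u(y)} .
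\end{equation}
The second relation follows from the Cauchy--Schwarz and Bessel
inequalities.

Take the formal logarithm $\log P=\sum_\rho L_\rho[\rho]$. It is
supported on the multiplicative semigroup generated by the ratios
$\lambda_i/\lambda$ $(i\ge1)$. For $0<\tau<1$, let
\[
K_\tau=\sum_{\rho\ge\tau}L_\rho .
\]
This is a polynomial in finitely many $P_\rho$, so we can write
\begin{equation}\label{KTAU}
K_\tau(x,y)=a_0(x)+b_0(y)+\sum_{i=1}^ra_i(x)b_i(y).
\end{equation}
Here all the functions are tame, $1,a_1,\dots,a_r$ are linearly
independent, and so are $1,b_1,\dots,b_r$. The space
$\VV_\tau={\rm span}(1,a_1,\dots,a_r)$ does not depend on the choice of
this representation. Note that $a_0$ is left out.

We call the side $X$ {\it normal} if for all $\tau$ and all $s>0$, every
function in $\VV_\tau$ is normally distributed (possibly constant) under
$\nu_s$. The kernels belonging to the side $Y$ are the transposes of
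those belonging to $X$.

\begin{claim}\label{STRUCTURE}
If $X$ and $Y$ are normal, then the component $X\cup Y$ is Gaussian.
\end{claim}

In this proof, means, orthogonality and independence refer to $\nu_2$
and $\nu_2'$. We go through the elements $\tau$ of the semigroup in
decreasing order. Suppose that we have found finitely many numbers
$\sigma_i>\tau$ in the semigroup, independent standard normal tame
functions $g_i$ on $X$, and such functions $g_i'$ on $Y$, so that the
series
\[
\widetilde P=\prod_i\sum_{j\ge0}h_j(g_i(x))\,h_j(g_i'(y))\,[\sigma_i^j]
\]
agrees with $P$ at all $\rho>\tau$. At the start the product is empty.
Put $\Delta=P_\tau-\widetilde P_\tau$.

The series $\log P-\log\widetilde P$ vanishes above $\tau$, and its
coefficient at $\tau$ is $\Delta$. By (\ref{MEHLER}), $\log M_z(a,b)$
equals $ab(z+z^3+z^5+\cdots)$ plus terms that depend only on $a$ or only
on $b$. Hence, up to adding a function of $x$ and a function of $y$,
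\begin{equation}\label{KDELTA}
K_\tau=\Delta+\sum_in_i\,g_i(x)g_i'(y),
\end{equation}
where $n_i\ge1$ is the number of odd $j$ with $\sigma_i^j\ge\tau$.

The column space of $\widetilde P_\rho$ is spanned by the products
$\prod_ih_{j_i}(g_i)$ with $\prod_i\sigma_i^{j_i}=\rho$. So $g_i$ lies
in the column space of $\widetilde P_{\sigma_i}=P_{\sigma_i}$.
Consequently $1$ and the $g_i$ are orthogonal to the column spaces of
$P_\tau$ and $\widetilde P_\tau$, and hence to that of $\Delta$. The same
is true for row spaces. By (\ref{KDELTA}), the space $\VV_\tau$ is
therefore spanned by $1$, the $g_i$, and the column space of $\Delta$.

Since $X$ is normal, all these functions are jointly normal. So the
column space of $\Delta$ is not just orthogonal to the family $(g_i)$,
but independent of it. In particular, it is orthogonal to the column
space of $\widetilde P_\tau$. Since $Y$ is normal, the row spaces of
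$\Delta$ and $\widetilde P_\tau$ are orthogonal too. Thus the nonzero
singular values of $\Delta$ are among those of
$P_\tau=\widetilde P_\tau+\Delta$, which all equal $1$. So we can write
$\Delta=\sum g_l(x)g'_l(y)$ with new orthonormal functions $g_l$ and
$g_l'$. We add these to our lists with $\sigma_l=\tau$, which completes
the induction step.

In the limit $\widetilde P=P$, and
$\sum\sigma_i^2\le\sum\lambda_i^2/\lambda^2<\infty$. In
$L^2(\nu_2\times\nu'_2)$ we get
\[
\frac{W(x,y)}{u(x)u(y)}=1+\sum_{\rho<1}\rho P_\rho(x,y)
=\prod_iM_{\sigma_i}(g_i(x),g'_i(y)).
\]
If $X\ne Y$, we extend $g_i$ to $Y$ by $g_i'$. If $X=Y$, then each
$\Delta$ is symmetric, so we can choose $g_l'=\pm g_l$ and use
$M_\sigma(a,-b)=M_{-\sigma}(a,b)$. This gives (G1). Any finite set of the
$g_i$ lies in a common $\VV_\tau$, which gives (G2).

\subsection{Finding a cumulant}

The nodes in our reduction will have large degree. So we need to know
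that a failure of normality remains visible under $\nu_D$ for large $D$.
We denote the $d$-th cumulant of $a$ under $\nu$ by $\kappa_d(a;\nu)$.

\begin{claim}\label{CUMULANT}
Let $a$ be a tame function on $X$ that is not normally distributed under
some $\nu_s$, $s>0$. Then there are integers $d\ge3$ and $C$ such that
for every integer $N\ge1$, some integer $D\in[N,CN]$ satisfies
$|\kappa_d(a;\nu_D)|\ge2^{-CN^2}$.
\end{claim}

Put $v=\sqrt\lambda\,u\le1$, and let $e$ be a positive integer with
$|a|=O(v^{-e})$. The function $A_j(s)=\int_Xa^jv^s\,d\mu$ is bounded and
analytic for ${\rm Re}\,s>ej$. The expression
\[
f_d(s)=A_0(s)^d\,\kappa_d(a;\nu_s)
\]
is a polynomial in $A_0,\dots,A_d$, so it extends to a bounded analytic
function for ${\rm Re}\,s>ed$.

We first show that $f_d\not\equiv0$ for some $d\ge3$. Suppose not. Then
for real $s>ej$,
\begin{equation}\label{WICK}
A_j=A_0\cdot\gamma_j(A_1/A_0,\,A_2/A_0),
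\end{equation}
where the polynomial $\gamma_j$ expresses the $j$-th moment of a normal
distribution in terms of the first two. The right side is analytic near
every real $s>2e$. For even $j$, the left side is the Laplace transform
of a positive measure. By Landau's theorem, the abscissa of convergence
of such a transform is a singular point \cite[Chapter II, \S5]{Wid}. So
this abscissa is at most $2e$. Hence all moments are finite and satisfy
(\ref{WICK}) for $s>2e$, and $a$ is normal under these $\nu_s$.

It follows that $\chi(\theta)=\int_Xe^{i\theta a}v^s\,d\mu$ satisfies
\[
\chi(\theta+3\delta)\,\chi(\theta+\delta)^3=\chi(\theta+2\delta)^3\,\chi(\theta)
\qquad(\theta,\delta\in\R)
\]
for $s>2e$. Both sides are analytic for ${\rm Re}\,s>0$, so the identity
holds for every $s>0$. It says that the continuous function $\log\chi$
has vanishing third differences near $0$. So $\log\chi$ is a quadratic
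polynomial there, and $a$ is normal under every $\nu_s$. This is a
contradiction.

Now choose $d$ with $f_d\not\equiv0$. Let $f(s)$ be a constant multiple
of $f_d(s+ed)$ with $|f|\le1$ for ${\rm Re}\,s>0$. Fix $s_0\in(0,1)$
with $f(s_0)\ne0$, and an integer $c$ with $c^{-s_0}\le|f(s_0)|/2$. Let
\[
B(s)=\prod_{j=N}^{cN}\frac{j-s}{j+s},\qquad
\eta=\sum_{j=N}^{cN}\frac{|f(j)|}{|B_j(j)|},
\]
where $B_j$ is the product $B$ without its $j$-th factor. The function
$f-\sum_jf(j)B_j/B_j(j)$ is bounded by $1+\eta$ and vanishes at the zeros
of $B$. By the maximum principle it is bounded by $(1+\eta)|B|$. Since
$|B(s_0)|\le\prod_j(1-s_0/j)\le c^{-s_0}$, we get
\[
|f(s_0)|\le\eta+(1+\eta)|f(s_0)|/2,
\]
and so $\eta\ge|f(s_0)|/4$. As $|B_j(j)|\ge(2cN)^{-cN}$, some $j$ has
$|f(j)|\ge2^{-O(N^2)}$. Taking $D=j+ed$ and using $A_0(D)\le1$, we obtain
the Claim.

\medskip

We now fix the data for the reduction. The operator of $W$ is compact,
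so among the non-Gaussian components there is one whose top singular
value is largest. From now on, $\lambda$ denotes this value. Let $\XX$
be the finite set of all sides with top singular value $\lambda$,
whether Gaussian or not. By Claim \ref{STRUCTURE}, some side
$X_0\in\XX$ is not normal. Fix $\tau$ and $a\in\VV_\tau$ witnessing
this, and take $d$ and $C$ from Claim \ref{CUMULANT}. For every
$X\in\XX$, fix a representation (\ref{KTAU}) with this same $\tau$. Let
$e$ be a common tameness exponent of all the functions in these
representations.

\subsection{A counting problem on the torus}

For $n\ge6$, consider a circuit with $2n$ wires and $2n$ layers, both
indexed cyclically by $\Z_{2n}$. Layer $i$ has a gate on the wires
$j,j+1$ for every $j\equiv i\pmod2$. Represent each gate by two nodes
joined by $d-2$ parallel edges. The {\it lower} node receives the two
input wires, and the {\it upper} node emits the two output wires.
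Subdivide each edge of this $d$-regular multigraph once, and call the
result $F$.

The graph $F$ is connected, simple and bipartite. One class $A$ consists
of nodes of degree $d$, and the other class $B$ of nodes of degree $2$.
Let $m=|E(F)|=4dn^2$. The gates $(i,j)=(p+q,p-q)$ with $0\le p,q<n$ form
an $n\times n$ grid minor, so $F$ has treewidth at least $n$.

An {\it instance} is a graph $I$ on $V(F)\times\{1,2,3,4\}$ whose edges
project onto edges of $F$. A {\it solution} is a map
$s:V(F)\to\{1,2,3,4\}$ such that $(v,s(v))$ and $(w,s(w))$ are adjacent
for all $vw\in E(F)$. Let $\#I$ be the number of solutions. Fix an
instance $I_*$ with exactly one solution.

\begin{claim}\label{HARD}
Computing $\#I$ from $n$ and $I$ is \#P-hard.
\end{claim}

Let each node subdividing a wire carry one bit. Let the lower node of a
gate carry its two input bits, and the upper node its two output bits.
The nodes between them copy the lower node, and their edges to the upper
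node can impose any relation between input and output. So we can simulate
any nondeterministic circuit whose gates act on adjacent wires. The first
layer requires all inputs to be $0$ and guesses a truth assignment. The
next layers evaluate a formula by swapping, copying and Boolean gates.
The last layer requires the answer to be true and resets all wires to
$0$. Then the solutions correspond bijectively to the satisfying
assignments.

\medskip

Let $\delta(v)$ be the set of edges of $F$ at $v$. For
$b\in\Z_2^{V(F)}$ we define a bipartite graph $H_b$, the product of $I$
with a Cai--F\"urer--Immerman graph. Its nodes are the triples
$(v,s,\alpha)$, where $(v,s)\in V(I)$ and $\alpha\in\Z_2^{\delta(v)}$ has
coordinate sum $b(v)$. We join $(v,s,\alpha)$ to $(w,s',\alpha')$ if
$(v,s)$ and $(w,s')$ are adjacent in $I$ and $\alpha_{vw}=\alpha'_{vw}$.
We speak of $A$-nodes and $B$-nodes according to the class of $v$. Their
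numbers do not depend on $I$ or $b$.

For $z\in\Z_2^{E(F)}$, let $\partial z(v)$ be the sum of $z$ over
$\delta(v)$. Adding the restriction of $z$ to each $\alpha$ gives an
isomorphism
\[
\theta_z:\ H_b\to H_{b+\partial z}.
\]
So, up to isomorphisms that preserve $v$ and $s$, the graph $H_b$ depends
only on the parity of $\sum_vb(v)$. We write $H_0$ for the case $b=0$,
and $H_1$ for the case when $b$ is the indicator of a fixed node $v_0$.

Let $X\in\XX$ and $D\ge em$. Give the nodes $p$ of $H_b$ independent
spins $x_p$, distributed by $\nu_D$ on the $A$-nodes and by $\nu'_D$ on
the $B$-nodes. Put
\[
S_b=\sum_{pp'\in E(H_b)}K_\tau(x_p,x_{p'}),
\]
where $p$ is the $A$-node of the edge. Write (\ref{KTAU}) as a sum of
$r+2$ products $a^{(l)}(x)b^{(l)}(y)$. For a bipartite multigraph $F'$
with classes $A',B'$, define
\[
w_X(F')=\sum_{l}\ \prod_{v\in A'}\kappa\bigl(a^{(l(\varepsilon))}:\varepsilon\ni v\bigr)
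\prod_{v\in B'}\kappa\bigl(b^{(l(\varepsilon))}:\varepsilon\ni v\bigr).
\]
Here $l$ assigns one of the $r+2$ products to each edge $\varepsilon$,
and $\kappa$ denotes the joint cumulant under $\nu_D$ or $\nu'_D$.

\begin{claim}\label{FILTER}
$\E S_0^m-\E S_1^m=m!\,2^{m-|V(F)|+1}\,w_X(F)\cdot\#I$.
\end{claim}

Expand $S_b^m$ as a sum over sequences of $m$ edges of $H_b$, and express
the moments on each side in terms of cumulants. A joint cumulant vanishes
unless all its arguments depend on the same spin. Therefore
\[
\E S_b^m=\sum_{\pi,\pi'}w_X(F_{\pi,\pi'})\hom(F_{\pi,\pi'},H_b).
\]
Here $\pi$ and $\pi'$ range over the partitions of $\{1,\dots,m\}$. The
multigraph $F_{\pi,\pi'}$ has their blocks as nodes, and its $j$-th edge
joins the two blocks containing $j$. Homomorphisms are required to
respect the classes.

Each homomorphism into $H_b$ projects to a homomorphism
$f:F_{\pi,\pi'}\to F$. For a fixed $f$, the labels $s$ and the labels
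$\alpha$ are chosen independently of each other, and only the latter
depend on $b$.

Suppose that there is a node $v$ of $F$ such that every node in
$f^{-1}(v)$ misses an edge of $\delta(v)$, meaning that none of its
edges is mapped to it. Flipping one missed coordinate of $\alpha$ at each
such node shows that the number of lifts of $f$ does not change when
$b(v)$ is changed. So $f$ contributes $0$ to the difference.

Otherwise every $v$ has a preimage whose edges cover $\delta(v)$. Both
graphs have $m$ edges and no isolated nodes, so $f$ is an isomorphism.
The triples $(\pi,\pi',f)$ of this kind correspond to the $m!$ orderings
of $E(F)$. For each of them there are $\#I$ choices of the labels $s$.
The choices of the labels $\alpha$ correspond to the solutions of
$\partial z=b$. There are $2^{m-|V(F)|+1}$ of these for $H_0$, and none
for $H_1$. This proves the formula.

\medskip

We chose the torus because its reflections prevent cancellation in
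$w_X(F)$, as in the chessboard estimates of statistical mechanics.

\begin{claim}\label{POSITIVE}
We have $w_X(F)\ge0$ for all $X\in\XX$, and
\[
w_{X_0}(F)\ge\bigl(2^{-O(D)}\,|\kappa_d(a;\nu_D)|\bigr)^{4n^2}.
\]
\end{claim}

A cumulant of order at least $2$ vanishes if one of its arguments is
constant. So the terms $a_0(x)$ and $b_0(y)$ do not contribute, and we
may assume that $r\ge1$. Let $\Gamma$ be the covariance matrix of
$b_1,\dots,b_r$ under $\nu_D'$. Let $\kappa$ be the $d$-th cumulant tensor
of the random vector $\Gamma^{1/2}(a_1,\dots,a_r)\T$ under $\nu_D$. Then
$w_X(F)$ is obtained by placing the symmetric tensor $\kappa$ at every
node of the unsubdivided multigraph and contracting along the edges.

A gate acts on $\R^r\otimes\R^r$ by the matrix
$R_{ij,kl}=\sum_o\kappa_{ijo}\kappa_{klo}$, where $o$ ranges over the
$(d-2)$-tuples of indices. This matrix is positive semidefinite, and its
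trace is $|\kappa|^2$, the sum of the squared entries of $\kappa$. Let
$U_0$ and $U_1$ be the operators of an even and an odd layer. They are
positive semidefinite, so the $r^{2n}$ eigenvalues of $U_0U_1$ are
nonnegative, and
\[
w_X(F)=\tr(U_0U_1)^n\ge\bigl(r^{-2n}\tr(U_0U_1)\bigr)^n .
\]
Reading $\tr(U_0U_1)$ across the wires gives
$\tr(U_0U_1)=\tr\widehat R^{2n}$, where $\widehat R_{ik,jl}=R_{ij,kl}$.
The matrix $\widehat R$ is symmetric, and its Rayleigh quotient at the
vector $(\delta_{ik})$ is $|\kappa|^2/r$. Hence
\[
w_X(F)\ge(|\kappa|/r)^{4n^2}.
\]

It remains to bound $|\kappa|$ for $X=X_0$. For a small enough
$\varepsilon>0$, the functions $1,b_1,\dots,b_r$ are still linearly
independent on the set where $\sqrt\lambda\,u\ge\varepsilon$. On this set
$\nu'_D\ge\varepsilon^D\mu$. So the least eigenvalue of $\Gamma$ is at
least $2^{-O(D)}$. Up to an additive constant, $a$ is therefore a linear
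combination of the coordinates of $\Gamma^{1/2}(a_1,\dots,a_r)\T$ with
coefficients of size $2^{O(D)}$. Thus
$|\kappa_d(a;\nu_D)|\le2^{O(D)}|\kappa|$, as required.

\subsection{Constructing the test graphs}

Let $\SSS$ be the semigroup generated by the ratios $\lambda_i/\lambda<1$
of all sides in $\XX$. Let $\rho_1>\dots>\rho_q$ be its elements that are
at least $\tau$. Choose $0<\tau'<\tau$ so that all its other elements are
at most $\tau'$, and choose an integer $J\ge1$ with $\rho_1^{J+1}<\tau$.
These constants depend only on $W$. Put
\[
M=qJm+1,\qquad D_0=M\,|V(H_0)|+em,
\]
and let $D$ be an integer with $D_0\le D\le CD_0$.

Let $k,\ell\ge3$ be odd, and let $N=(N_1,\dots,N_q)\in\{0,\dots,Jm\}^q$.
We construct a graph $G_b(N)$, starting from the nodes of $H_b$. Join
every $A$-node $p$ to every $B$-node $p'$ by $M$ new paths. If
$pp'\in E(H_b)$, then $N_j$ of these paths have length $k+2j$, for
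$j=1,\dots,q$. All the other paths have length $\ell$. Finally, attach
pendant paths of length $\ell$ until every node of $H_b$ has degree $D$.

The graph $G_b(N)$ is connected, simple and bipartite. The number $\Pi$
of paths used depends only on $n$ and $D$. The graphs $H_0$ and $H_1$
have equally many edges, and so do $G_0(N)$ and $G_1(N)$.

\begin{claim}\label{GAME}
Duplicator wins the bijective game on $G_0(N)$ and $G_1(N)$ with
$\lfloor n/2\rfloor$ pairs of pebbles.
\end{claim}

We adapt the strategy of Dawar and Richerby \cite{DR}. Give each node of
$G_b(N)$ a {\it support} in $V(F)$. A node $(v,s,\alpha)$ and the nodes of
its pendant paths have support $\{v\}$. The inner nodes of a path from
$(v,s,\alpha)$ to $(w,s',\alpha')$ have support $\{v,w\}$. If we number
parallel paths and pendant paths in a fixed way, then $\theta_z$ extends
to an isomorphism $G_b(N)\to G_{b+\partial z}(N)$. Its value at a node
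depends only on the coordinates of $z$ at the edges meeting the support.
Moreover, the subgraph induced by the nodes whose supports avoid $v$ does
not depend on $b(v)$.

By the theorem of Seymour and Thomas \cite{ST}, a graph of treewidth at
least $n$ has a {\it haven}. This assigns to each set $U$ of at most $n$
nodes a component $\beta(U)$ of $F-U$, in such a way that
$\beta(U')\subseteq\beta(U)$ whenever $U\subseteq U'$.

Let $U$ be the union of the supports of the pebbled nodes. Duplicator
maintains a node $v\in\beta(U)$ and a vector $z$ with
$\partial z={\bf1}_{v_0}+{\bf1}_v$, such that $\theta_z$ matches the
pebbles. Since $G_{\partial z}(N)$ agrees with $G_1(N)$ away from $v$,
the pebbles then define a partial isomorphism. Initially $v=v_0$ and
$z=0$. Lifting a pair of pebbles preserves the invariant.

For each possible support $Q$, Duplicator chooses a path inside
$\beta(U)$ from $v$ to a node of $\beta(U\cup Q)$, and adds its indicator
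to $z$ to get $z_Q$. The nodes with support $Q$ are mapped by
$\theta_{z_Q}$. This defines a bijection. The path avoids $U$, so
$\theta_{z_Q}$ still matches the old pebbles. Thus the invariant holds
whichever node Spoiler chooses.

\medskip

For $X\in\XX$, choose the spins $x_p$ as before, and define the random
series
\[
Z_b=\prod_{pp'\in E(H_b)}P(x_p,x_{p'}).
\]
We write $\E_X$ for the expectation belonging to $X$. Put
\[
y(N)=\lambda^{\Pi-|E(G_0(N))|}\bigl(t(G_0(N),W)-t(G_1(N),W)\bigr).
\]

\begin{claim}\label{ORACLE}
There is a constant $\gamma<1$, and there are numbers $c_X$ between
$2^{-\poly(n)}$ and $2^{\poly(n)}$ depending only on $X$, $n$ and $D$,
such that
\[
\Bigl|\,y(N)-\sum_{X\in\XX}c_X\Bigl(\E_X\prod_{j=1}^qZ_0(k+2j)^{N_j}
-\E_X\prod_{j=1}^qZ_1(k+2j)^{N_j}\Bigr)\Bigr|\le2^{\poly(n)}\gamma^\ell .
\]
The polynomial does not depend on $k$ or $\ell$.
\end{claim}

We use (\ref{SIDES}) with an $A$-node as the root, and distinguish three
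kinds of components.

Those with top singular value greater than $\lambda$ are Gaussian, by the
choice of $\lambda$. By Theorem \ref{EASY} and Claim \ref{GAME}, they
contribute equally to the two densities.

On the union of those with a smaller top singular value, $W$ has operator
norm $\lambda'<\lambda$. There $W_i\le(\lambda')^{i-2}$ for $i\ge3$. At
least one path has length $\ell$, so these components contribute at most
$\lambda^{-\Pi}(\lambda'/\lambda)^{\ell-2}$ in absolute value to $y(N)$.

Finally, let $X\in\XX$. By (\ref{PATH}), every normalized path kernel
$\lambda^{1-i}W_i$ is at most $1/\lambda$, and
\[
|\lambda^{1-\ell}W_\ell(x,y)-u(x)u(y)|\le\rho_1^{\ell-2}/\lambda .
\]
So, within the permitted error, we may replace the kernels of the paths
of length $\ell$ by $u(x)u(y)$. Every node of $H_b$ then carries the
weight $u^D$, and the free end of every pendant path carries the weight
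$u$. The remaining factor is $\prod_jZ_b(k+2j)^{N_j}$. We take $c_X$ to be
the product of the integrals of all these weights over the appropriate
sides. This gives the Claim.

\subsection{Extracting the number of solutions}

The Vandermonde system
\begin{equation}\label{VANDER}
\sum_{j=1}^q\xi_j\rho_i^{k+2j}=1\qquad(i=1,\dots,q)
\end{equation}
has a unique solution, and it satisfies $|\xi_j|=O(\tau^{-k})$. Let
$\Lambda(z)=\sum_{i=1}^J(-1)^{i-1}(z-1)^i/i$, and define numbers
$\zeta_N$ by
\[
\Bigl(\sum_{j=1}^q\xi_j\Lambda(z_j)\Bigr)^m=\sum_N\zeta_N\,z_1^{N_1}\cdots z_q^{N_q}.
\]
There are at most $(Jm+1)^q=\poly(n)$ terms, and
$\sum_N|\zeta_N|\le2^{O(km)}$. Put
\[
\omega(D)=m!\,2^{m-|V(F)|+1}\sum_{X\in\XX}c_X\,w_X(F).
\]
This number does not depend on $I$, $k$ or $\ell$.

\begin{claim}\label{EXTRACT}
$\displaystyle\Bigl|\sum_N\zeta_Ny(N)-\omega(D)\cdot\#I\Bigr|
\le2^{\poly(n)}\Bigl((\tau'/\tau)^k+2^{O(km)}\gamma^\ell\Bigr)$.
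\end{claim}

Fix $X$ and $b$, and let
\[
\Phi=\prod_{pp'\in E(H_b)}\frac1{\lambda u(x_p)u(x_{p'})}\ \ge1 .
\]
By (\ref{PATH}) we have $\|Z_b-1\|\le\|Z_b\|\le\Phi$, and so
$\|\Lambda(Z_b)\|\le J\Phi^J$. By the choice of $J$, the series
$\Lambda(Z_b)$ agrees at all $\rho\ge\tau$ with
\[
\log Z_b=\sum_{pp'\in E(H_b)}\log P(x_p,x_{p'}).
\]
So it has no constant term, and its coefficients at $\rho_1,\dots,\rho_q$
add up to $S_b$. In particular $|S_b|=O(\Phi^J)$. All its other terms have
$\rho\le\tau'$. Evaluating at $k+2j$ and using (\ref{VANDER}), we get
\[
\sum_{j=1}^q\xi_j\Lambda\bigl(Z_b(k+2j)\bigr)=S_b+O\bigl((\tau'/\tau)^k\Phi^J\bigr).
\]
So the $m$-th power of the left side differs from $S_b^m$ by at most
$2^{O(m)}(\tau'/\tau)^k\Phi^{Jm}$. In $\Phi^{Jm}$, each $1/u(x_p)$ occurs
with exponent at most $Jm|V(H_0)|\le D$. Hence
$\E_X\Phi^{Jm}\le2^{\poly(n)}$. The assertion now follows from Claims
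\ref{ORACLE} and \ref{FILTER}.

\medskip

To evaluate the sum in Claim \ref{EXTRACT}, we need the real numbers
$\lambda,\rho_1,\dots,\rho_q$. The oracle supplies them.

\begin{claim}\label{CONSTANTS}
With an oracle for $\EVAL(W)$, these numbers can be computed to $p$ digits
in time $\poly(p)$.
\end{claim}

Let $\alpha_1>\alpha_2>\cdots$ be the distinct absolute values of the
nonzero eigenvalues of $W$, with multiplicities $n_1,n_2,\dots$. Our
numbers are fixed products of powers of finitely many $\alpha_j$. For the
cycle $C_{2i}$ we have
\[
t(C_{2i},W)-\sum_{l<j}n_l\alpha_l^{2i}=n_j\alpha_j^{2i}\bigl(1+2^{-\Omega(i)}\bigr).
\]
So if $\alpha_1,\dots,\alpha_{j-1}$ can be computed in polynomial time,
then so can $\alpha_j$, by taking a $2i$-th root with $i=O(p)$. The
finitely many multiplicities and exponents needed are built into the
machine.

\medskip

We can now finish the proof. By Claim \ref{POSITIVE}, every term in
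$\omega(D)$ is nonnegative. By Claims \ref{CUMULANT} and \ref{POSITIVE},
there is a polynomial $p(n)$ such that
\[
\max_{D_0\le D\le CD_0}\omega(D)\ge2^{-p(n)}.
\]
Put $\varepsilon=2^{-p(n)}4^{-|V(F)|}/10$. Choose first $k$ and then
$\ell>k+2q$, both polynomial in $n$, so that the error in Claim
\ref{EXTRACT} is at most $\varepsilon/2$. The graphs $G_b(N)$ then have
polynomial size, and their densities enter $\sum_N\zeta_Ny(N)$ with
coefficients of size at most $2^{\poly(n)}$. So by Claim \ref{CONSTANTS},
we can compute $\omega(D)\cdot\#I$ within $\varepsilon$ in polynomial
time, for any instance $I$ and any $D$ in our range.

We do this first for $I_*$ and all $D$, and keep the $D$ that gives the
largest value. With this $D$, we do it for the given instance $I$. Since
$\#I\le4^{|V(F)|}$, the quotient of the two results differs from $\#I$ by
at most
\[
\frac{\varepsilon\,(1+4^{|V(F)|})}{2^{-p(n)}-\varepsilon}<\frac12 .
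\]
Rounding gives $\#I$. By Claim \ref{HARD}, $\EVAL(W)$ is \#P-hard. All the
graphs submitted to the oracle are connected, simple and bipartite.

For $I_*$ and the chosen $D$, the sum $\sum_N\zeta_Ny(N)$ is nonzero. So
$t(G_0(N),W)\ne t(G_1(N),W)$ for some $N$. Since $n$ is arbitrary, Claim
\ref{GAME} shows that $t(.,W)$ has infinite WL-dimension. This proves
Theorem \ref{MAIN}.

\section{Extensions: Signed kernels, infinite dimension and planar graphs}

The weighted graphs of \cite{FLS} may have negative edge weights. Theorem
\ref{MAIN} gives a hardness criterion in that setting too. Let
$U:\Omega^2\to[-1,1]$ be symmetric and measurable, with rows
$U_x=U(x,.)\in L^2(\mu)$. Then $W(x,y)=\langle U_x,U_y\rangle^2$ is a
graphon. We have $t(G,W)=t(G^\circ,U)$, where $G^\circ$ arises from $G$ by
replacing each edge by two paths of length two. So $\EVAL(U)$ is \#P-hard
unless all components of $W$ are Gaussian.

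If $U$ has finite rank, then so does $W$, which is the Gram kernel of the
vectors $U_x\otimes U_x$. By Corollary \ref{DICH}(c), $\EVAL(U)$ is then
\#P-hard unless almost all rows of $U$ lie on finitely many lines through
the origin. We do not have a complete classification of signed kernels. It
would have to combine Gaussian components with the Hadamard matrices of
\cite{GGJT}.

Theorems \ref{EASY} and \ref{MAIN} characterize finite WL-dimension for
all graphons. The circuits in Theorem \ref{EASY}, on the other hand,
require finitely many components of finite dimension. For the other
Gaussian graphons we make no claim about efficient evaluation.

Finally, our test graphs have large degrees and are far from planar. For
finite nonnegative matrices, the planar problem was recently classified by
Cai and Tang \cite{CT} and by Liu and Meng \cite{LM}. Any planar analogue
for all graphons must include the Gaussian ones among its exceptional
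cases.

\end{document}
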